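\documentclass{amsart}
\usepackage{a4wide,amsmath,amssymb,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Smoothly contractible Hamiltonian loops]{Smoothly contractible Hamiltonian loops on 2--fold blow-ups of elliptic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the 2-point blow-up $X$ of a simply connected elliptic surface with two multiple fibres, equipped with a K\"ahler form for which the exceptional spheres have more area than the reduced multiple fibres. We show that $\pi_1(\Ham(X))$ has a free abelian direct summand of infinite rank whose elements are all contractible in $\Diff(X)$. Thus a non-contractible Hamiltonian loop can be smoothly contractible, and the fundamental group of the Hamiltonian group of a closed simply connected manifold need not be finitely generated.

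These loops generate a free Lie algebra under the Samelson product, so the kernel of $\pi_k(\Ham(X))\to\pi_k(\Diff(X))$ has infinite rank for every $k\geq 1$. We construct them by moving one of the blown-up points, following the use of the evaluation fibration by Anjos and Eden, and we distinguish them by linking exceptional spheres with pseudo-holomorphic tori. As an application, we find infinitely many symplectic spheres in $X$ that are smoothly, but not symplectically, isotopic.
\end{abstract}

\subjclass[2020]{Primary 53D35; Secondary 53D45, 57K43, 57S05}
\keywords{Hamiltonian loop, symplectomorphism group, Samelson product, elliptic surface, $J$-holomorphic curves}

\maketitle
\tableofcontents

\section{Introduction}

A basic way to measure the rigidity of a closed symplectic manifold $(X,\omega)$ is to study the homomorphisms
\[
j_k:\pi_k(\Symp(X,\omega))\longrightarrow \pi_k(\Diff(X)).
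\]
Most of what is known concerns dimension 4 and goes back to the work of M.~Gromov \cite{Gro}. P.~Seidel \cite{SeiLec} showed that squared Dehn twists often give non-trivial elements of $\ker j_0$, and N.~Sheridan and I.~Smith \cite{SheSmi} found K3 surfaces for which this kernel is infinitely generated. P.~Kronheimer \cite{Kro} detected families of symplectic forms by means of curves of non-positive area. Further elements of $\ker j_0$ were obtained in this way by V.~Shevchishin and G.~Smirnov \cite{SheSmir} and by Smirnov \cite{SmiTori}. The computations of M.~Abreu and D.~McDuff \cite{Abr,AbrMcD} for ruled surfaces give elements of $\ker j_k$ in positive even degrees.

Degree one, the case of Hamiltonian loops, is one of the subjects of McDuff's surveys \cite{McDSur,McDLoops}. The map $j_1$ often fails to be surjective, as shown by Smirnov \cite{SmiFlop} and J.~Lin \cite{Lin}. Non-trivial loops come from circle actions and, by work of J.~K\k{e}dra \cite{Ked} and McDuff \cite{McDBlow}, from moving a blown-up point. The fundamental group has been computed for many small rational surfaces \cite{LalPin,AnjPin,AnjEde,LiLiWu}, and in those computations it is finitely generated. To our knowledge, the following two questions have remained open.
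\begin{enumerate}
\item[(Q1)] On a closed symplectic manifold, can a loop be contractible in $\Diff(X)$ without being contractible in $\Ham(X,\omega)$?
\item[(Q2)] If $X$ is closed and simply connected, must $\pi_1(\Ham(X,\omega))$ be finitely generated?
\end{enumerate}
The goal of this paper is to show that the answer to (Q1) is yes and the answer to (Q2) is no, already for K\"ahler surfaces.

Our starting point is the method of S.~Anjos and S.~Eden \cite{AnjEde}, which builds on \cite{LalPin,AnjPin}; see \cite{AKP} for a recent development. They identify the symplectomorphism group of a small blow-up of a rational surface $M$ with the stabilizer of a point of $M$. The evaluation fibration then turns the classes of $\pi_2(M)$ into Hamiltonian loops, and their Whitehead products into Samelson products. If $M$ is simply connected, this gives a finitely generated group of loops. We apply the same idea to a blow-up which is too large to be moved across two tori in $M$. The complement of these tori has an infinite cyclic cover, and an exceptional sphere of $M$ has infinitely many lifts to it. We show that the Hamiltonian group distinguishes these lifts, although the diffeomorphism group does not.

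More precisely, let $Y$ be a simply connected, projective, relatively minimal elliptic surface with exactly two multiple fibres $pF_p$ and $qF_q$. We assume that $F_p$ and $F_q$ are smooth, that $\gcd(p,q)=1$ and that $p>q\geq 3$. The Dolgachev surface with $(p,q)=(4,3)$ is an example \cite{BHPV,FriMor}. Let $F$ be the class of a fibre, let $H$ be an ample class, and put
\begin{equation}\label{sizes}
d=H\cdot F,\qquad c_2=\frac{d}{q}+1,\qquad c_1=c_2+1.
\end{equation}
Let $X=Y\#2\overline{\CP}{}^2$, with exceptional classes $E_1$ and $E_2$. In Section \ref{forms} we equip $X$ with a K\"ahler form $\omega$ Poincar\'e dual to
\[
\Lambda=H+NF-c_1E_1-c_2E_2,
\]
where $N$ is any sufficiently large integer. Since $X$ is simply connected, $G=\Ham(X,\omega)$ is the identity component of $\Symp(X,\omega)$. The Samelson product, which is induced by the commutator map of $G$, makes $\pi_*(G)\otimes\Q$ a graded Lie algebra.

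\begin{theorem}\label{main}
There are classes $y_n\in\pi_1(G)$, $n\in\Z\setminus\{0\}$, which vanish in $\pi_1(\Diff(X))$ and form a basis of a free abelian direct summand of $\pi_1(G)$. They generate a free graded Lie subalgebra of $\pi_*(G)\otimes\Q$. In particular, the kernel of $\pi_k(G)\to\pi_k(\Diff(X))$ has infinite rank for every $k\geq1$.
\end{theorem}

The full statement, given in Section \ref{proofmain}, says that the loop space of an infinite wedge of 2-spheres is a homotopy retract of $G$ and contracts in $\Diff(X)$. When $Y$ is a Dolgachev surface, $X$ is homeomorphic to $\CP^2\#11\overline{\CP}{}^2$.

The classes $y_n$ are represented by the commutators $\varphi^{-n}\psi_t\varphi^n\psi_t^{-1}$. The loop $\psi_t$ moves the second blown-up point over the first exceptional sphere, as in \cite{Ked,McDBlow,AnjEde}. The symplectomorphism $\varphi$ moves that point around a multiple fibre. It is a close relative of the elliptic twists of \cite{SheSmir}, since $F_p-E_2$ is a class of genus one, square $-1$ and negative area. The stratification of almost complex structures that we use is of the kind introduced in \cite{Abr}. The new step is Proposition \ref{components}, which shows that the stratum on which $E_1$ degenerates has infinitely many components.

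\subsubsection*{Organization of the paper}
In Section \ref{structure} we construct the K\"ahler forms and describe the relevant $J$-holomorphic curves for every compatible $J$. In Section \ref{homotopy} we separate the components of the stratum, define the loops, study their Samelson products and prove the main theorem. Section \ref{applications} contains applications, and Section \ref{special} shows that the loops disappear when the blow-ups are small. The two appendices state the standard results on virtual cycles and on strata that we use.

\section{The \texorpdfstring{$J$}{J}-holomorphic curves in the blow-up}\label{structure}

\subsection{The K\"ahler forms}\label{forms}

Write the elliptic fibration as $f:Y\to\C\cup\{\infty\}$, with the coordinate chosen so that
\begin{equation}\label{div}
\operatorname{div}(f)=pF_p-qF_q .
\end{equation}
The normal bundles of $F_p$ and $F_q$ are torsion of orders $p$ and $q$, and the canonical bundle formula gives $K_Y=(\chi(\cO_Y)-\frac1p-\frac1q)F$ in rational homology \cite[III.8 and V.12]{BHPV}. The coefficient is positive because $\chi(\cO_Y)\geq1$. Since $F=pF_p=qF_q$ in homology, $pq$ divides $d$. It follows from \eqref{sizes} that $c_1$ and $c_2$ are integers and that
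\begin{equation}\label{ineq}
\frac dp<\frac dq<c_2<c_1<2c_2,\qquad c_1+c_2<d .
\end{equation}
For the last inequality, note that $d-c_1-c_2=\frac dq(q-2)-3\geq p-3>0$.

Let $U\subset Y$ be the union of the smooth non-multiple fibres. Let $M$ be the blow-up of $Y$ at a point of $U$, let $S\subset M$ be the exceptional curve, and let $U_1\subset M$ be the preimage of $U$. The blow-up of $M\times M$ along the diagonal is a smooth holomorphic family
\[
\cX\longrightarrow M
\]
whose fibre $X_s$ is the blow-up of $M$ at $s$. We write $E_1$ for the class of the total transform of $S$ and $E_2$ for the class of the new exceptional curve. Pull-backs of $f$, $H$, $F$, $F_p$ and $F_q$ keep their names. As $M$ is simply connected, the homology groups of all the $X_s$ are canonically identified. We put
\[
A=E_1-E_2 .
\]
When $s\in S$, the proper transform of $S$ in $X_s$ is a sphere in class $A$.

Fix $s_0\in S$ and put $X=X_{s_0}$. The map $f:U_1\to\C^*$ is surjective on fundamental groups, because $U$ is a bundle with connected fibres over the complement of a finite set in $\C^*$. So we can choose a smooth loop $\gamma:\R/\Z\to U_1$ such that $f\circ\gamma$ has winding number one. We arrange that $\gamma(0)=s_0$ and that $\gamma(t)\notin S$ for $t\notin\Z$.

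\begin{lemma}\label{kahler}
For all sufficiently large $N$ there is a smooth family of K\"ahler forms $\omega_s$ on $X_s$, Poincar\'e dual to $\Lambda$, for $s$ in a neighbourhood of $S\cup\gamma$.
\end{lemma}

\begin{proof}
Let $s\in U_1$. We claim that $\Lambda_0=H-c_1E_1-c_2E_2$ has positive degree on every component of every fibre of $f:X_s\to\CP^1$. The components contracted in $Y$ have class $E_1$, $E_2$ or $A$, and degree $c_1$, $c_2$ or $1$. A smooth fibre through one or both blown-up points has a proper transform in class $F-E_1$, $F-E_2$ or $F-E_1-E_2$, of degree at least $d-c_1-c_2>0$. On all other components $\Lambda_0$ agrees with $H$. This proves the claim.

Hence $\Lambda_0$ is $f$-ample and $\Lambda_0+NF$ is ample for large $N$ \cite[Section 1.7]{Laz}. These classes come from line bundles on $\cX$. A metric with positive curvature on $X_s$ extends to one with positive curvature on all nearby fibres, and increasing $N$ preserves positivity. By compactness, every large $N$ works near all of $S\cup\gamma$. We patch the curvature forms with a partition of unity on $M$.
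\end{proof}

Put $\omega=\omega_{s_0}$. Its class is integral, and
\[
\omega(E_i)=c_i,\qquad \omega(A)=1,\qquad \omega(F_p)=d/p,\qquad \omega(F_q)=d/q .
\]
By Moser's theorem, $\cX$ is a locally trivial symplectic fibration near $S\cup\gamma$. Parallel transport for a symplectic connection along $\gamma$ gives symplectomorphisms $\Psi_t:(X,\omega)\to(X_{\gamma(t)},\omega_{\gamma(t)})$ for $t\in\R$, with $\Psi_0=\mathrm{id}$. We define
\[
\varphi=\Psi_1\in\Symp(X,\omega),
\]
so that $\Psi_n=\varphi^n$ for $n\in\Z$. Let $\cJ$ be the contractible space of $\omega$-compatible almost complex structures on $X$. Let $J_t\in\cJ$ be the pull-back by $\Psi_t$ of the complex structure of $X_{\gamma(t)}$. In particular $J_n=(\varphi^n)^*J_0$.

\subsection{Configurations of \texorpdfstring{$J$}{J}-holomorphic curves}

We use the following standard facts \cite{McDRat,McDSal}. Distinct simple $J$-holomorphic curves have non-negative intersection number. This number is zero only if they are disjoint, and it is one only if they meet transversally at a single point. A simple $J$-holomorphic sphere $Z$ satisfies $Z\cdot Z+K_X\cdot Z\geq-2$, with equality exactly when it is embedded. Embedded $J$-holomorphic spheres of square $-1$ are regular, so they persist when $J$ varies slightly. The class of an embedded symplectic sphere of square $-1$ has an embedded $J$-holomorphic representative for an open dense set of $J\in\cJ$, and it is represented by a stable map of genus zero for every $J$.

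\begin{lemma}\label{tori}
Let $C$ be $F_p$ or $F_q$. For every $t\in\R$ there is exactly one $J_t$-holomorphic stable map of genus one, without marked points, in the class of $C$. It is the inclusion of $C$, and it is regular. Consequently, for every $J\in\cJ$ the class of $C$ is represented by a $J$-holomorphic stable map of genus one.
\end{lemma}

\begin{proof}
We work in $X_{\gamma(t)}$. The blown-up points do not lie on $C$, so its normal bundle $\nu$ is still a non-trivial line bundle of degree zero. Thus $H^0(C,\nu)=H^1(C,\nu)=0$. The vanishing of $H^1$ means that $C$ is regular. The vanishing of $H^0$, together with the exact sequence $0\to\cO\to\cO(C)\to\nu\to0$, gives $h^0(\cO(C))=1$. Homologous divisors on a simply connected projective surface are linearly equivalent, so $C$ is the only effective divisor in its class.

A stable map of genus one in this class therefore has one component that maps isomorphically onto $C$. Any other components would form trees of constant spheres, which stability excludes. Hence the genus one Gromov--Witten invariant of the class is $\pm1$, and the last assertion follows.
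\end{proof}

\begin{lemma}\label{positive}
Let $J\in\cJ$. A simple $J$-holomorphic sphere $Z$ with $K_X\cdot Z<0$ is embedded and has class $E_1$ or $E_2$.
\end{lemma}

\begin{proof}
We have $K_X=\kappa F_p+E_1+E_2$ with $\kappa>0$. Each of $F_p$, $E_1$ and $E_2$ is represented by a $J$-holomorphic stable map, and $Z$ has negative intersection with one of them. Hence $Z\cdot Z<0$. The adjunction inequality now forces $Z\cdot Z=K_X\cdot Z=-1$, and $Z$ is embedded.

Suppose that the class of $Z$ is neither $E_1$ nor $E_2$. For a generic almost complex structure all three classes have embedded representatives, so $Z\cdot E_i\geq0$. The class of $Z$ is also represented by an effective divisor for the complex structure $J_0$, and $F$ is nef, so $Z\cdot F_p\geq0$. Therefore $K_X\cdot Z\geq0$, a contradiction.
\end{proof}

Define
\[
\cD=\{J\in\cJ:\ A\text{ is represented by an embedded $J$-holomorphic sphere}\}.
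\]
Note that $J_n\in\cD$ for all $n\in\Z$. The statement about $E_2$ in the next lemma is an instance of a general result of M.~Pinsonnault on exceptional classes of minimal area \cite{Pin}.

\begin{lemma}\label{config}
For each $J\in\cJ$ and $i=1,2$, all $J$-holomorphic stable maps of genus zero in class $E_i$ have the same image $\Sigma_i(J)$. The set $\Sigma_2(J)$ is always an embedded sphere. Moreover:
\begin{itemize}
\item if $J\notin\cD$, then $\Sigma_1(J)$ is an embedded sphere;
\item if $J\in\cD$, then $\Sigma_1(J)$ is the union of $\Sigma_2(J)$ and an embedded sphere in class $A$, and these meet transversally at one point.
\end{itemize}
In particular, $\cD$ is closed in $\cJ$.
\end{lemma}

\begin{proof}
Since $K_X\cdot E_i=-1$, some component of a stable map in class $E_i$ covers a simple sphere $Z$ with $K_X\cdot Z<0$. By Lemma \ref{positive}, $Z$ is embedded and has class $E_1$ or $E_2$. If its class is $E_i$, it accounts for the whole area and is the image of the stable map. As $c_2<c_1$, this is always the case for $i=2$.

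The remaining possibility is that $i=1$ and $Z$ has class $E_2$. Since $c_1<2c_2$, the sphere $Z$ is covered once. The other components have total class $A$ and total area $1$. Because $[\omega]$ is integral, exactly one of them is non-constant, and it is simple. It is embedded because $A\cdot A+K_X\cdot A=-2$, and it meets $Z$ as stated because $A\cdot E_2=1$.

The classes $E_1$, $E_2$ and $A$ have negative square, so each has at most one embedded representative. Since $A\cdot E_1=-1$, the classes $A$ and $E_1$ cannot both have one. This proves the description of $\Sigma_i(J)$. It also shows that $\cJ\setminus\cD$ is the open set on which $E_1$ has an embedded representative.
\end{proof}

The next lemma is where the lower bound on the sizes of the blow-ups enters.

\begin{lemma}\label{disjoint}
For every $J\in\cJ$, the image of a $J$-holomorphic stable map in class $F_p$ or $F_q$ is disjoint from $\Sigma_1(J)\cup\Sigma_2(J)$.
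\end{lemma}

\begin{proof}
Let $C$ be the class of the stable map. By \eqref{ineq}, each of its components has area less than $c_2$, so none of them covers a sphere in class $E_1$ or $E_2$. We have $C\cdot E_1=C\cdot E_2=0$. By positivity of intersections, the image misses $\Sigma_2(J)$, and it misses $\Sigma_1(J)$ if $J\notin\cD$.

If $J\in\cD$, no component covers the sphere in class $A$, since that sphere meets $\Sigma_2(J)$. As $C\cdot A=0$, the image misses that sphere too.
\end{proof}

\section{Homotopy groups of the Hamiltonian group}\label{homotopy}

By Proposition \ref{stratum}, $\cD$ is a co-orientable submanifold of $\cJ$ of codimension two. We first show that it has infinitely many components. We then attach a loop in $G$ to each of the components that we have found.

\subsection{Components of the stratum}

\begin{proposition}\label{components}
The structures $J_n$, $n\in\Z$, lie in pairwise distinct components of $\cD$.
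\end{proposition}

\begin{proof}
Suppose that $n<m$ and that a smooth path in $\cD$ leads from $J_m$ to $J_n$. Concatenate the path $J_t$, $t\in[n,m]$, with this path, after making both constant near their ends. Since $\cJ$ is contractible, the resulting loop extends to a smooth family $\{J^w\}_{w\in S^2}$. The equator is the union of an arc $I$, which carries the structures $J_t$, and an arc $I'$, which carries the path in $\cD$. Let $W$ be a closed hemisphere. Put $P=W\times X$ and $P_I=I\times X$, and let
\[
\Sigma_i=\{(w,x)\in S^2\times X:\ x\in\Sigma_i(J^w)\}.
\]
These sets are compact by Gromov's theorem. In this proof cohomology has rational coefficients.

\smallskip
\textit{Step 1: a linking class.} By Lemma \ref{disjoint}, the stable maps of genus one in classes $F_p$ and $F_q$ sweep out a compact subset of $S^2\times X$ which is disjoint from $\Sigma_1\cup\Sigma_2$. By Lemma \ref{tori}, we may apply Theorem \ref{virtual} to both classes, with $W_0=I$. After restricting to $P$, we obtain a compact set $T\subset P\setminus(\Sigma_1\cup\Sigma_2)$ and classes
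\[
\zeta_p,\ \zeta_q\in H^2(P,P\setminus T).
\]
Over $I$, the set $T$ is the union of the two submanifolds swept out by $F_p$ and $F_q$, and $\zeta_p$, $\zeta_q$ are their Thom classes. Changing signs if necessary, we may assume that these Thom classes correspond to the complex co-orientations.

Put $\zeta=p\zeta_p-q\zeta_q$. Its image in $H^2(P)\cong H^2(X)$ can be computed in a fibre over $I$, where it is dual to $pF_p-qF_q=0$. Hence there is a class
\[
\theta\in H^1(P\setminus T)\qquad\text{with}\qquad\delta\theta=\zeta .
\]

\smallskip
\textit{Step 2: the class $\theta$ over $I$.} The maps $\Psi_t$ identify $P_I$ with the pull-back of $\cX$ along $\gamma$. So the elliptic fibration defines a continuous map $f:P_I\setminus T\to\C^*$. Let $\theta'$ be the pull-back under $f$ of the generator of $H^1(\C^*;\Z)$. By \eqref{div}, it takes the value $p$ on a meridian of $F_p$ and $-q$ on a meridian of $F_q$. By the Thom isomorphism, $\delta\theta'$ is therefore the restriction of $\zeta$ to $(P_I,P_I\setminus T)$. Since $H^1(P_I)=0$, the coboundary map of this pair is injective on $H^1(P_I\setminus T)$. We conclude that
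\begin{equation}\label{winding}
\theta|_{P_I\setminus T}=\theta'.
\end{equation}

\smallskip
\textit{Step 3: the class $\theta$ on the exceptional curves.} The projection $\Sigma_i\cap P\to W$ is a surjective map of compact metric spaces. By Lemma \ref{config}, each fibre is homeomorphic to $S^2$ or to $S^2\vee S^2$, so its reduced cohomology vanishes in degrees $0$ and $1$. The Vietoris--Begle theorem \cite[Theorem 6.9.15]{Spa} gives $\check H^1(\Sigma_i\cap P)\cong \check H^1(W)=0$. Since $P\setminus T$ is a manifold, we may view $\theta$ as a \v{C}ech class. It follows that $\theta$ vanishes on every loop in $\Sigma_1\cap P$ and on every loop in $\Sigma_2\cap P$.

\smallskip
\textit{Step 4: the contradiction.} The spheres $\Sigma_2(J^w)$ are regular and unique, so $\Sigma_2$ is a 2-sphere bundle. Choose a section over the equator and write it as $\alpha\cdot\beta$, with $\alpha$ over $I$ and $\beta$ over $I'$. Since $J^w\in\cD$ for $w\in I'$, the path $\beta$ also lies in $\Sigma_1$, by Lemma \ref{config}.

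The set $\Sigma_1\cap P_I$ is the preimage of $I\times S$ under the blow-down map $P_I\to I\times M$. It is path connected, and $f$ is constant on it. Choose a path $\alpha'$ in $\Sigma_1\cap P_I$ with the same endpoints as $\alpha$. By Step 3, $\theta$ vanishes on both $\alpha\cdot\beta$ and $\alpha'\cdot\beta$. Hence it vanishes on the loop $\alpha\cdot(\alpha')^{-1}$, which lies in $P_I\setminus T$.

On the other hand, the sphere $\Sigma_2(J_t)$ blows down to the point $\gamma(t)$. Up to parametrization, $f\circ\alpha$ is therefore the path $f\circ\gamma|_{[n,m]}$, while $f\circ\alpha'$ is constant. By \eqref{winding}, the value of $\theta$ on $\alpha\cdot(\alpha')^{-1}$ is $m-n\neq0$. This contradiction completes the proof.
\end{proof}

We denote by $\cD_n$ the component of $\cD$ that contains $J_n$. Since $G$ is connected, it preserves each $\cD_n$.

\subsection{The loops}\label{loops}

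Consider the symplectic fibration $\cX|_S\to S$. Let $Q\to S$ be its principal $\Symp(X,\omega)$-bundle, whose points over $s$ are the symplectomorphisms $g:(X,\omega)\to(X_s,\omega_s)$. Since $S$ is simply connected, every component of $Q$ is a principal $G$-bundle over $S$. Let $Q_n$ be the component that contains $\varphi^n:X\to X_{s_0}$, and let
\[
x_n\in\pi_2(BG)=\pi_1(G)
\]
be the class of $Q_n$. If $\psi_t$ is a loop representing $x_0$, then $\varphi^{-n}\psi_t\varphi^n$ represents $x_n$. We define
\[
y_n=x_n-x_0,\qquad n\neq0 .
\]

\begin{lemma}\label{smooth}
The map $\varphi$ is smoothly isotopic to the identity, and every $y_n$ vanishes in $\pi_1(\Diff(X))$.
\end{lemma}

\begin{proof}
The smooth bundle $\cX$ is defined over all of $M$, where $\gamma$ is contractible. Its monodromy $\varphi$ along $\gamma$ is therefore smoothly isotopic to the identity. Conjugating $\psi_t$ by an isotopy from the identity to $\varphi^n$ gives a homotopy from $\psi_t$ to $\varphi^{-n}\psi_t\varphi^n$ in $\Diff(X)$.
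\end{proof}

Since $\cJ$ is contractible, $\mathcal B=EG\times_G\cJ$ is a model for $BG$. It contains the pairwise disjoint closed subsets $\mathcal Z_n=EG\times_G\cD_n$. In Appendix \ref{appB} we recall that each of them has a Thom class $a_n\in H^2(\mathcal B,\mathcal B\setminus\mathcal Z_n;\Z)$, defined up to sign.

\begin{lemma}\label{euler}
The class $x_n$ is represented by a sphere contained in $\mathcal Z_n$, and $a_n(x_n)=\pm1$.
\end{lemma}

\begin{proof}
Pulling back the complex structure of $X_s$ by $g\in Q_n$ defines a $G$-equivariant map $Q_n\to\cJ$. Its image is connected, lies in $\cD$ and contains $J_n$, so it lies in $\cD_n$. Combining it with an equivariant map $Q_n\to EG$, we obtain a map $S\to\mathcal Z_n$ that represents $x_n$.

By Appendix \ref{appB}, $a_n(x_n)$ is, up to sign, the degree of the line bundle over $S$ with fibres $H^1(A_s,\nu_s)$. Here $A_s\subset X_s$ is the sphere in class $A$ and $\nu_s$ is its normal bundle. The threefold $\cX|_S$ is the blow-up of $S\times M$ along the diagonal $\Delta\subset S\times S$. The spheres $A_s$ sweep out the proper transform of the divisor $S\times S$. This proper transform is isomorphic to $S\times S$, and its normal bundle is
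\[
\cO(0,-1)\otimes\cO(-\Delta)=\cO(-1,-2),
\]
where the first factor is the parameter space. The first direct image of this bundle under the first projection is $\cO(-1)\otimes H^1(\CP^1,\cO(-2))\cong\cO(-1)$, which has degree $-1$.
\end{proof}

From now on we choose the sign of $a_n$ so that $a_n(x_n)=1$.

\subsection{Samelson products}

To control all iterated products of the $x_n$ at once, we map $BG$ to a wedge. Let
\[
V=\bigvee_{n\in\Z}\CP^\infty,
\]
and let $h_n\in\pi_2(V)$ be the standard generator of the $n$-th summand. We work with spaces up to weak homotopy equivalence.

\begin{proposition}\label{collapse}
There is a map $\Phi:BG\to V$ such that $\Phi_*x_n=h_n$ for all $n\in\Z$.
\end{proposition}

\begin{proof}
The submanifold $\cD$ is closed and locally connected, so every union of its components is closed in $\cJ$. Hence the sets
\[
\mathcal B_n=\mathcal B\setminus\bigcup_{m\neq n}\mathcal Z_m,\qquad \mathcal B_\infty=\mathcal B\setminus\bigcup_{m}\mathcal Z_m
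\]
are open. By Proposition \ref{components}, the sets $\mathcal B_n$ cover $\mathcal B$, and any two of them intersect in $\mathcal B_\infty$.

Let $\mathcal K$ be the simplicial set of singular simplices of $\mathcal B$ that lie in some $\mathcal B_n$. By the theorem on small simplices, $\mathcal K$ is weakly equivalent to $\mathcal B$. Its quotient by $\operatorname{Sing}(\mathcal B_\infty)$ is the wedge of the quotients $\operatorname{Sing}(\mathcal B_n)/\operatorname{Sing}(\mathcal B_\infty)$. The restriction of $a_n$ to $H^2(\mathcal B_n,\mathcal B_\infty;\Z)$ defines a based map from the $n$-th of these quotients to $\CP^\infty=K(\Z,2)$. Taking the wedge of these maps defines $\Phi$.

By Lemma \ref{euler}, $x_n$ is represented by a sphere in $\mathcal B_n$ on which $a_n$ takes the value $1$. Hence $\Phi_*x_n=h_n$.
\end{proof}

\begin{lemma}\label{fold}
Let $L$ be the homotopy fibre of the fold map $\nabla:V\to\CP^\infty$. Then $L$ is homotopy equivalent to a wedge of 2-spheres, and $\pi_2(L)$ is the subgroup of $\pi_2(V)$ with basis $h_n-h_0$, $n\neq0$. Moreover, $\Omega L\to\Omega V$ has a left homotopy inverse.
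\end{lemma}

\begin{proof}
We may take $L$ to be the pull-back of the circle bundle $S^\infty\to\CP^\infty$. It is a union of copies of $S^\infty$, one for each $n\in\Z$, glued along a common circle. Each copy is contractible, so $L$ is equivalent to a union of discs with a common boundary. Collapsing one disc gives a wedge of 2-spheres.

The map $\nabla$ has a section. Therefore $\pi_2(L)=\ker\nabla_*$, which has the stated basis. Multiplying loops in $L$ with loops in the section gives an equivalence $\Omega L\times\Omega\CP^\infty\to\Omega V$, and this proves the last assertion.
\end{proof}

\subsection{Proof of the main theorem}\label{proofmain}

We now state the result in full.

\medskip
\noindent\textbf{Theorem \ref{main}.} \textit{Let $R=\bigvee_{n\neq0}S^2$, and let $\iota:R\to BG$ be a map that represents $y_n$ on the $n$-th sphere. Then:
\begin{enumerate}
\item[(i)] the composite $R\to BG\to B\Diff(X)$ is null-homotopic;
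\item[(ii)] the map $\Omega\iota:\Omega R\to G$ has a left homotopy inverse.
\end{enumerate}
Consequently, for every $k\geq1$, the map $\iota$ identifies $\pi_{k+1}(R)$ with a direct summand of $\pi_k(G)$. This summand has infinite rank and is contained in the kernel of $\pi_k(G)\to\pi_k(\Diff(X))$. For $k=1$ it is free abelian with basis $\{y_n\}$, and the $y_n$ generate a free graded Lie subalgebra of $\pi_*(G)\otimes\Q$.}

\begin{proof}
By Lemma \ref{smooth}, the composite in (i) is null-homotopic on each sphere, relative to the base point. This proves (i).

By Proposition \ref{collapse}, $\Phi\circ\iota$ represents $h_n-h_0$ on the $n$-th sphere. By Lemma \ref{fold}, it lifts to a map $\rho:R\to L$ which is an isomorphism on $\pi_2$. Both spaces are equivalent to wedges of 2-spheres, so $\rho$ is a homology isomorphism between simply connected spaces, and hence a homotopy equivalence. The composite
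\[
G\simeq\Omega BG\xrightarrow{\ \Omega\Phi\ }\Omega V\longrightarrow\Omega L\xrightarrow{\ (\Omega\rho)^{-1}\ }\Omega R,
\]
in which the middle arrow is given by Lemma \ref{fold}, is a left homotopy inverse of $\Omega\iota$. This proves (ii).

It follows that $\Omega\iota$ is split injective on homotopy groups. Being a loop map, it preserves Samelson products. By the Hilton--Milnor theorem, $\pi_*(\Omega R)\otimes\Q$ is the free graded Lie algebra on generators of degree 1 indexed by $n\neq0$. This Lie algebra is infinite dimensional in every positive degree. The remaining assertions follow.
\end{proof}

\begin{remark}
Seidel's representation \cite{SeiRep} does not detect these loops. It is equivariant for the action of $\Symp(X,\omega)$ by conjugation on $\pi_1(G)$ and the natural action on quantum homology. Since $\varphi$ acts trivially on homology, $x_n$ and $x_0$ have the same image. Thus the kernel of this representation has infinite rank.
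\end{remark}

\section{Applications}\label{applications}

Our first application concerns the isotopy problem for symplectic surfaces. Let $A_0\subset X$ be the $J_0$-holomorphic sphere in class $A$.

\begin{corollary}
The embedded symplectic spheres $\varphi^{-n}(A_0)$, $n\in\Z$, are all smoothly isotopic, but no two of them are isotopic through embedded symplectic spheres. In particular, $\varphi$ has infinite order in $\pi_0(\Symp(X,\omega))$.
\end{corollary}

\begin{proof}
The spheres are smoothly isotopic by Lemma \ref{smooth}, and $\varphi^{-n}(A_0)$ is $J_n$-holomorphic. Suppose that $\varphi^{-n}(A_0)$ and $\varphi^{-m}(A_0)$ are isotopic through symplectic spheres. As $X$ is simply connected, the isotopy extends to an ambient Hamiltonian isotopy, with endpoint $g\in G$. Then $g_*J_n$ lies in $\cD_n$, and $\varphi^{-m}(A_0)$ is holomorphic for both $g_*J_n$ and $J_m$. The compatible structures that make a given symplectic surface holomorphic form a connected set, which in this case is contained in $\cD$. Thus $\cD_n=\cD_m$, and $n=m$ by Proposition \ref{components}.
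\end{proof}

Next we consider the space $\mathcal S_\omega$ of symplectic forms on $X$ that are isotopic to $\omega$.

\begin{corollary}
The group $\pi_k(\mathcal S_\omega)$ has infinite rank for every $k\geq2$.
\end{corollary}

\begin{proof}
Moser's theorem gives a fibration $\Symp(X,\omega)\cap\Diff_0(X)\to\Diff_0(X)\to\mathcal S_\omega$. By its long exact sequence, $\pi_k(\mathcal S_\omega)$ surjects onto the kernel of $\pi_{k-1}(G)\to\pi_{k-1}(\Diff(X))$.
\end{proof}

Finally, the integral form of Theorem \ref{main} gives information on torsion and on the Pontryagin ring.

\begin{corollary}
For all $k\geq1$ and $j\geq2$, the kernel of $\pi_k(G)\to\pi_k(\Diff(X))$ has a direct summand isomorphic to a sum of infinitely many copies of $\pi_{k+1}(S^j)$. The Pontryagin ring $H_*(G;\Z)$ contains the free associative ring on the classes $y_n$. The positive degree part of this subring maps to zero in $H_*(\Diff(X);\Z)$.
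\end{corollary}

\begin{proof}
In the Hilton--Milnor decomposition of $\Omega R$, the factor $\Omega S^j$ occurs infinitely often for each $j\geq2$. By the Bott--Samelson theorem, $H_*(\Omega R;\Z)$ is the tensor algebra on $H_2(R;\Z)$, placed in degree one. Both claims now follow from parts (i) and (ii) of Theorem \ref{main}.
\end{proof}

\section{The case of small blow-ups}\label{special}

The loops $y_n$ exist only because the blow-ups are large. Let $\eta$ be the pull-back to $X_s$ of a K\"ahler form on $Y$ dual to $H+NF$. For $r\geq0$, the forms $\omega_s^r=\omega_s+r\eta$ are K\"ahler. After rescaling, increasing $r$ shrinks both blow-ups. The constructions of Sections \ref{forms} and \ref{loops} apply to these forms. They give a symplectomorphism $\varphi^{(r)}$ and classes $y_n^{(r)}\in\pi_1(\Ham(X,\omega^r_{s_0}))$, which are deformations of $\varphi$ and $y_n$.

\begin{proposition}
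If $r$ is a sufficiently large integer, then $\varphi^{(r)}$ is Hamiltonian and $y_n^{(r)}=0$ for all $n$.
\end{proposition}

\begin{proof}
For every $s\in M$, the class $-c_1E_1-c_2E_2$ is relatively ample for the blow-down $X_s\to Y$. Since $M$ is compact, the argument of Lemma \ref{kahler} shows that, for large $r$, the class of $\omega_s^r$ is K\"ahler on $X_s$ for all $s\in M$. Using a partition of unity, we extend the forms $\omega_s^r$ from a neighbourhood of $S\cup\gamma$ to all of $M$. Then $\cX\to M$ is a symplectic fibration, and the proof of Lemma \ref{smooth} applies inside the symplectomorphism group.
\end{proof}

So these loops are fragile, in the sense that a deformation of the symplectic form kills them. We have not determined the full homotopy type of $G$. Our argument relies on positivity of intersections, through Lemmas \ref{config} and \ref{disjoint}, and we make no claim in dimensions greater than four.

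\appendix

\section{The virtual cycle swept out by tori}\label{appA}

We use the virtual fundamental cycle of K.~Fukaya and K.~Ono \cite{FukOno}, in the version for families given by H.~V.~L\^e and K.~Ono \cite{LeOno}. We need only its existence and its agreement with the moduli space where the latter is regular. We state these two properties in the form used in Proposition \ref{components}.

Let $(X,\omega)$ be a closed symplectic 4-manifold, and let $C\in H_2(X;\Z)$ be a non-zero class with $K_X\cdot C=0$. Let $\{J^w\}$ be a smooth family of compatible almost complex structures parametrized by a closed oriented manifold $B$. Let $\mathcal M$ be the compact space of pairs $(w,u)$, where $u$ is a $J^w$-holomorphic stable map in class $C$, of genus one and with one marked point. Denote by $T_0$ the image of the evaluation map $\mathcal M\to B\times X$.

\begin{theorem}[\cite{FukOno,LeOno}]\label{virtual}
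Let $W_0\subset B$ be compact. Suppose that for every $w\in W_0$ there is exactly one unmarked $J^w$-holomorphic stable map of genus one in class $C$, and that it is a regular embedded torus. Then, for every neighbourhood $\mathcal N$ of $T_0$, there are a compact set $T\subset\mathcal N$ and a class
\[
\zeta\in H^2\big(B\times X,(B\times X)\setminus T;\Q\big)
\]
with the following property. Over a neighbourhood of $W_0$, the set $T$ coincides with $T_0$, it is a submanifold of codimension two, and $\zeta$ is its Thom class for some co-orientation.
\end{theorem}

We indicate how this statement is read off from the cited constructions. The space $\mathcal M$ has an oriented Kuranishi structure of dimension $\dim B+2$, to which the evaluation map extends. By Gromov compactness and the implicit function theorem, the hypothesis on $W_0$ holds on a neighbourhood of $W_0$. Over that neighbourhood $\mathcal M$ is a regular bundle of tori with trivial isotropy, and evaluation is an embedding. Choose a small transverse multisection that leaves the equation unperturbed near $W_0$. Its zero set carries a rational cycle of dimension $\dim B+2$. We take $T$ to be the image of this zero set, and $\zeta$ to be the Poincar\'e dual of the cycle, with support in $T$. No independence of choices is needed.

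\section{The stratum and its Thom classes}\label{appB}

The following description of strata is standard. See \cite{Abr} and \cite{AGK} for the proof, and \cite[Section 7]{AnjPin} and \cite[Appendix B]{AnjEde} for its use in blow-ups.

\begin{proposition}\label{stratum}
Let $A$ be a class in a closed symplectic 4-manifold with $A\cdot A=-2$ and $K_X\cdot A=0$. The set of compatible $J$ for which $A$ is represented by an embedded $J$-holomorphic sphere is a co-oriented Fr\'echet submanifold of $\cJ$ of real codimension two. Its normal space at $J$ is naturally the cokernel of the linearized Cauchy--Riemann operator of that sphere. If $J$ is integrable, this cokernel is the first cohomology group of the holomorphic normal bundle of the sphere.
\end{proposition}

In our situation, each $\cD_n$ is closed and connected. By the Thom isomorphism, $H^i(\cJ,\cJ\setminus\cD_n;\Z)$ is zero for $i<2$ and is $\Z$ for $i=2$. The pair $(\mathcal B,\mathcal B\setminus\mathcal Z_n)$ fibres over the simply connected space $BG$, with fibre $(\cJ,\cJ\setminus\cD_n)$. Its Serre spectral sequence gives
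\[
H^2(\mathcal B,\mathcal B\setminus\mathcal Z_n;\Z)\cong\Z,
\]
and $a_n$ denotes a generator of this group.

A sphere in $\mathcal B$ is given by a principal $G$-bundle over $S^2$ together with a section of the associated bundle with fibre $\cJ$. If the section is smooth and transverse to $\cD_n$, then $a_n$ counts its intersections with $\cD_n$, with signs. If instead it takes values in $\cD_n$, we push it off along a transverse section of the pulled-back normal bundle. The intersections of the perturbed section with $\cD_n$ are the zeros of that normal section. Hence, in this case, the value of $a_n$ is the Euler number of the bundle of cokernels, as used in Lemma \ref{euler}.

\begin{thebibliography}{99}

\bibitem{Abr} M. Abreu, \emph{Topology of symplectomorphism groups of $S^2\times S^2$}, Invent. Math. 131 (1998), 1--23.

\bibitem{AGK} M. Abreu, G. Granja and N. Kitchloo, \emph{Compatible complex structures on symplectic rational ruled surfaces}, Duke Math. J. 148 (2009), 539--600.

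\bibitem{AbrMcD} M. Abreu and D. McDuff, \emph{Topology of symplectomorphism groups of rational ruled surfaces}, J. Amer. Math. Soc. 13 (2000), 971--1009.

\bibitem{AnjEde} S. Anjos and S. Eden, \emph{The homotopy Lie algebra of symplectomorphism groups of 3-fold blow-ups of $(S^2\times S^2,\sigma_{std}\oplus\sigma_{std})$}, Michigan Math. J. 68 (2019).

\bibitem{AKP} S. Anjos, J. K\k{e}dra and M. Pinsonnault, \emph{Embedding more than 8 symplectic balls in $\CP^2$}, arXiv:2605.24161.

\bibitem{AnjPin} S. Anjos and M. Pinsonnault, \emph{The homotopy Lie algebra of symplectomorphism groups of 3-fold blow-ups of the projective plane}, Math. Z. 275 (2013), 245--292.

\bibitem{BHPV} W. Barth, K. Hulek, C. Peters and A. Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem{FriMor} R. Friedman and J. Morgan, \emph{Smooth four-manifolds and complex surfaces}, Springer, 1994.

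\bibitem{FukOno} K. Fukaya and K. Ono, \emph{Arnold conjecture and Gromov--Witten invariant}, Topology 38 (1999), 933--1048.

\bibitem{Gro} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985), 307--347.

\bibitem{Ked} J. K\k{e}dra, \emph{Fundamental group of $\Symp(M,\omega)$ with no circle action}, Arch. Math. (Brno) 45 (2009).

\bibitem{Kro} P. Kronheimer, \emph{Some non-trivial families of symplectic structures}, preprint, 1997.

\bibitem{LalPin} F. Lalonde and M. Pinsonnault, \emph{The topology of the space of symplectic balls in rational 4-manifolds}, Duke Math. J. 122 (2004), 347--397.

\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{LeOno} H. V. L\^e and K. Ono, \emph{Parameterized Gromov--Witten invariants and topology of symplectomorphism groups}, in: Groups of diffeomorphisms, Adv. Stud. Pure Math. 52 (2008), 51--75.

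\bibitem{LiLiWu} J. Li, T.-J. Li and W. Wu, \emph{Symplectic $(-2)$-spheres and the symplectomorphism group of small rational 4-manifolds II}, Trans. Amer. Math. Soc. 375 (2022).

\bibitem{Lin} J. Lin, \emph{The family Seiberg--Witten invariant and nonsymplectic loops of diffeomorphisms}, preprint, 2022.

\bibitem{McDRat} D. McDuff, \emph{The structure of rational and ruled symplectic 4-manifolds}, J. Amer. Math. Soc. 3 (1990), 679--712.

\bibitem{McDSur} D. McDuff, \emph{A survey of the topological properties of symplectomorphism groups}, in: Topology, geometry and quantum field theory, London Math. Soc. Lecture Note Ser. 308 (2004).

\bibitem{McDBlow} D. McDuff, \emph{The symplectomorphism group of a blow up}, Geom. Dedicata 132 (2008), 1--29.

\bibitem{McDLoops} D. McDuff, \emph{Loops in the Hamiltonian group: a survey}, in: Symplectic topology and measure preserving dynamical systems, Contemp. Math. 512 (2010).

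\bibitem{McDSal} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem{Pin} M. Pinsonnault, \emph{Maximal compact tori in the Hamiltonian group of 4-dimensional symplectic manifolds}, J. Mod. Dyn. 2 (2008), 431--455.

\bibitem{SeiRep} P. Seidel, \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. 7 (1997), 1046--1095.

\bibitem{SeiLec} P. Seidel, \emph{Lectures on four-dimensional Dehn twists}, Lecture Notes in Math. 1938, Springer, 2008, 231--267.

\bibitem{SheSmi} N. Sheridan and I. Smith, \emph{Symplectic topology of K3 surfaces via mirror symmetry}, J. Amer. Math. Soc. 33 (2020), 875--915.

\bibitem{SheSmir} V. Shevchishin and G. Smirnov, \emph{Elliptic diffeomorphisms of symplectic 4-manifolds}, J. Symplectic Geom. 18 (2020).

\bibitem{SmiFlop} G. Smirnov, \emph{From flops to diffeomorphism groups}, Geom. Topol. 26 (2022).

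\bibitem{SmiTori} G. Smirnov, \emph{Symplectic mapping class groups of blowups of tori}, J. Topol. 16 (2023).

\bibitem{Spa} E. Spanier, \emph{Algebraic topology}, McGraw-Hill, 1966.

\end{thebibliography}

\end{document}
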